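\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{rems}[thm]{Remarks}

\newcommand{\R}{\mathbb{R}}
\newcommand{\s}{\mathbb{S}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\loc}{{\rm loc}}
\newcommand{\Lip}{{\rm Lip}}
\newcommand{\dx}{\,\mathrm{d}x}
\newcommand{\dr}{\,\mathrm{d}r}
\newcommand{\jap}[1]{\langle{#1}\rangle}

\title[From the ground state energy to Lieb--Thirring inequalities]{On the negative eigenvalues of perturbed quasilinear operators: from the ground state energy to Lieb--Thirring inequalities}
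\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $-\Delta_p+V$ be a nonnegative quasilinear operator, critical or not, perturbed by a potential $-W$. We show that an integral bound on the ground state energy extends, up to a constant factor, to the sum over all negative minimax eigenvalues. This gives Cwikel--Lieb--Rozenblum, Lieb--Thirring and Hardy--Lieb--Thirring inequalities for $p\neq2$, including the limiting cases determined by weak coupling. For $p=2$ it removes the loss of exponent in the abstract derivation of Lieb--Thirring inequalities from Sobolev inequalities.
\end{abstract}

\maketitle

\section{\bf Introduction and main results}

\subsection{The set up}
Let $1<p<\infty$, let $\Omega\subset\R^N$ be a domain and let $V\in L^\infty_\loc(\Omega)$. The operator $-\Delta_p+V$ corresponds to the functional
\[
Q_0[u]=\int_\Omega\big(|\nabla u|^p+V|u|^p\big)\dx .
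\]
Our only standing hypothesis is that $-\Delta_p\phi+V\phi^{p-1}=0$ has a positive weak solution $\phi\in C^1(\Omega)$. By the Allegretto--Piepenbrink theorem \cite[Theorem 2.3]{PT}, this amounts to $Q_0\geq0$ on $C_c^\infty(\Omega)$. The operator is called {\em critical} if $Q_0[u]\geq\int W|u|^p\dx$ fails for every continuous $W\geq 0$, $W\not\equiv0$. In that case $\phi$ is unique up to a factor, and we denote this ground state by $\phi_0$.

For $0\leq W\in L^1_\loc(\Omega)$ put
\[
Q_W[u]=Q_0[u]-\int_\Omega W|u|^p\dx .
\]
Given an open set $D\subset\Omega$, let $\Sigma_k(D)$ consist of the nonempty compact sets $\A=-\A$ which lie in a finite dimensional subspace of $C_c^\infty(D)$, do not contain $0$, and have Krasnoselskii genus at least $k$. The last condition means that every odd continuous map $\A\to\R^{k-1}$ has a zero. The {\em minimax eigenvalues} and their negative parts are
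\begin{equation}\label{minimax}
\lambda_k(W;D)=\inf_{\A\in\Sigma_k(D)}\ \max_{u\in\A}\frac{Q_W[u]}{\|u\|_p^p}\,,\qquad
E_k(W;D)=\max\{-\lambda_k(W;D),0\}.
\end{equation}
We omit $D$ when $D=\Omega$, and we allow $E_k=\infty$. Thus $\lambda_1(W)$ is the ground state energy, and for $p=2$ the $\lambda_k(W)$ are the Courant--Fischer values. Our aim is to estimate the whole sequence $(E_k(W))$.

For $p=2$ and $V=0$ the basic estimates are the inequalities
\begin{equation}\label{linear}
\sum_kE_k(W)^\gamma\leq C\int_{\R^N}W^{\gamma+N/2}\dx
\end{equation}
of Lieb and Thirring \cite{LT} and, for $\gamma=0$, of Cwikel, Lieb and Rozenblum (CLR) \cite{Cw,L,R}. If the unperturbed operator is critical, the admissible exponents are limited by the weak coupling behavior of $\lambda_1(\alpha W)$, found in \cite{Si,KS}. The limiting cases have required separate arguments, see \cite{W,HLT} for $N=1$ and \cite{KVW} for $N=2$. Hardy potentials $V$ were treated in \cite{EF,FL}.

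There is also an abstract linear theory. By the work of Li and Yau \cite{LY} and Levin and Solomyak \cite{LS}, a Sobolev inequality for a Markovian form implies a CLR bound. Frank, Lieb and Seiringer \cite{FLS} showed that a bound on $E_1(W)^\gamma$ with $\gamma>0$ implies a weak-type bound of order $\gamma$ on the sequence $(E_k(W))$, and bounds on its moments of order larger than $\gamma$. These results rely on the Birman--Schwinger principle and on heat kernels.

Neither tool exists for $p\neq2$, and the known results on potential perturbations concern mainly $\lambda_1$. The order of $\lambda_1(\alpha W)$ as $\alpha\to0_+$ was determined by Ekholm, Frank and Kova\v{r}\'{\i}k \cite{EFK} for $N\leq p$ and $V=0$, and by Das, Kova\v{r}\'{\i}k and Pinchover \cite{DKP} for $N>p$ and critical $V$. The higher minimax eigenvalues have been studied for the Dirichlet $p$-Laplacian and on closed manifolds, see \cite{Fr,Gr,Ma,BBP}. We are not aware of a counterpart of \eqref{linear} for $p\neq2$ in the literature.

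We prove that, for every $p$ and every nonnegative $Q_0$, the whole sequence $(E_k(W))$ is controlled by ground state energies on disjoint subsets of $\Omega$. As a consequence, an inequality
\begin{equation}\label{form}
\sum_kf(E_k(W))\leq C\int_\Omega G(x,W(x))\dx
\end{equation}
with $G$ of polynomial growth holds as soon as it holds for the first term of the sum. In particular, each of the five weak coupling laws of \cite{EFK,DKP} is reflected in an inequality for all eigenvalues and all couplings. These inequalities are listed in Table \ref{table}.

\begin{table}[ht]
\renewcommand{\arraystretch}{1.6}
\begin{tabular}{|c|c|c|c|}
\hline
Dimension & Critical potential & $f(E)$ & $G(x,W)$\\
\hline\hline
$N<p$ & $V=0$ & $E^{1-N/p}$ & $W$\\ \hline
$N=p$ & $V=0$ & $\log^{1-N}(e+1/E)$ & $W\log^{N-1}(e+W)$\\ \hline
$p<N<p^2$ & $V\in C_c(\R^N)$ & $E^{\frac{N-p}{p(p-1)}}$ & $W\phi_0^p+W^{N/p}$\\ \hline
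$N=p^2$ & $V\in C_c(\R^N)$ & $E\log(e/E)$ & $W\phi_0^p+W^{N/p}$\\ \hline
$N>p^2$ & $V\in C_c(\R^N)$ & $E$ & $W\phi_0^p+W^{N/p}$\\ \hline
\end{tabular}
\medskip
\caption{Inequality \eqref{form} for critical operators in $\R^N$. In the last three rows the formula for $f$ applies to $E\leq1$, and $f(E)=1$ for $E\geq1$.}
\label{table}
\end{table}

\subsection{Main results}
Call $f:[0,\infty]\to[0,\infty]$ a {\em gauge} if it is nondecreasing, left continuous, finite on $[0,\infty)$, and $f(0)=0$. Examples are $f(E)=E^\gamma$ with $\gamma\geq0$, where $E^0$ means $\one_{\{E>0\}}$. Define
\[
\cP_f(W)=\sup\ \sum_if\big(E_1(W;D_i)\big),
\]
where the supremum is over all finite families of pairwise disjoint open sets $D_i\subset\Omega$.

\begin{thm}\label{thm-main}
For every $s>0$ there is a constant $C(p,s)$ such that, for all $N$, $\Omega$, $V$, $W$ as above and every gauge $f$,
\begin{equation}\label{main}
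\cP_f(W)\ \leq\ \sum_{k}f(E_k(W))\ \leq\ C(p,s)\,\sup_{t\geq1}\,t^{-s}\,\cP_f(tW).
\end{equation}
\end{thm}

In particular, $\sum_kf(E_k(\alpha W))=O(\alpha^s)$ as $\alpha\to\infty$ if and only if $\cP_f(\alpha W)=O(\alpha^s)$. Since integrals are additive over disjoint sets, we also obtain the following principle.

\begin{thm}\label{thm-transfer}
Let $f$ be a gauge and $s>0$. Let $G:\Omega\times[0,\infty)\to[0,\infty]$ be a Borel function with $G(x,0)=0$ and $G(x,t\tau)\leq t^sG(x,\tau)$ for all $t\geq1$, $\tau\geq0$. If
\begin{equation}\label{one}
f(E_1(W))\leq\int_\Omega G(x,W(x))\dx\qquad\text{for all }\ 0\leq W\in L^1_\loc(\Omega),
\end{equation}
then, for the same potentials $W$,
\[
\sum_kf(E_k(W))\leq C(p,s)\int_\Omega G(x,W(x))\dx .
\]
\end{thm}

For powers, this says that Sobolev type inequalities and Lieb--Thirring inequalities are equivalent.

\begin{cor}\label{cor-sob}
Let $\gamma\geq0$, $s\geq1$ and $q=ps/(s-1)\in(p,\infty]$. If
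\begin{equation}\label{sob}
E^{\gamma/s}\|u\|_q^p\leq K\big(Q_0[u]+E\|u\|_p^p\big)\qquad\text{for all }\ E>0,\ u\in C_c^\infty(\Omega),
\end{equation}
then
\begin{equation}\label{lt}
\sum_kE_k(W)^\gamma\leq L\int_\Omega W^s\dx\qquad\text{for all }\ 0\leq W\in L^1_\loc(\Omega)
\end{equation}
with $L=C(p,s)K^s$. Conversely, \eqref{lt} implies \eqref{sob} with $K=L^{1/s}$.
\end{cor}

The next two theorems are applications. The first one extends \eqref{linear} and its versions with a sharp Hardy term.

\begin{thm}\label{thm-LT}
The inequality
\[
\sum_kE_k(W)^\gamma\leq C(N,p,\gamma)\int_\Omega W^{\gamma+N/p}\dx
\]
holds for all $0\leq W\in L^1_\loc(\Omega)$ in each of the following cases.
\begin{enumerate}
\item $\Omega=\R^N$ and $V=0$, where $\gamma\geq0$ if $N>p$, $\gamma>0$ if $N=p$, and $\gamma\geq1-N/p$ if $N<p$.
\item $p<N$, $\Omega=\R^N\setminus\{0\}$, $V=-\big(\frac{N-p}{p}\big)^p|x|^{-p}$ and $\gamma>0$.
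\item $2\leq p<N$, $\Omega\neq\R^N$ is convex, $V=-\big(\frac{p-1}{p}\big)^p\,{\rm dist}(x,\partial\Omega)^{-p}$ and $\gamma\geq0$.
\end{enumerate}
\end{thm}

\begin{thm}\label{thm-critical}
Let $\Omega=\R^N$. Let $V=0$ if $N\leq p$. If $N>p$, let $V\in C_c(\R^N)$ be critical and normalize $\phi_0(0)=1$. Then \eqref{form} holds for all $0\leq W\in L^1_\loc(\R^N)$, with $f$ and $G$ as in Table \ref{table} and $C=C(N,p,V)$. If $N>p$, then also
\begin{equation}\label{count}
\#\{k:\lambda_k(W)<0\}\leq1+C\int_{\R^N}W^{N/p}\dx .
\end{equation}
\end{thm}

Section \ref{sec-general} contains the proofs of Theorems \ref{thm-main} and \ref{thm-transfer} and of Corollary \ref{cor-sob}. The applications are proved in Sections \ref{sec-zero} and \ref{sec-V}.

\begin{rems}
\begin{enumerate}
\item Let $0\leq W\in C_c(\R^N)$, $W\not\equiv0$. By \cite{EFK,DKP}, in each row of Table \ref{table} both sides of \eqref{form}, evaluated at $\alpha W$, are of order $\alpha$ as $\alpha\to0_+$. So the behavior of $f$ at zero is optimal. For large $\alpha$ there are at least $c\,\alpha^{N/p}$ disjoint cubes $D_i$ with $E_1(\alpha W;D_i)\geq c\,\alpha$. By the first inequality in \eqref{main}, the two sides of \eqref{form} therefore have the same order also as $\alpha\to\infty$, except for a logarithmic factor when $N=p$.

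\item The ranges of $\gamma$ in Theorem \ref{thm-LT} cannot be enlarged. For $N<p$ this follows from \cite{EFK}. For $N=p$ and in case (2), the value $\gamma=0$ is excluded by criticality.

\item Theorem \ref{thm-transfer} appears to be new in this generality even for $p=2$. It sharpens the result of \cite{FLS} quoted above by keeping the exponent $\gamma$, and it includes the limiting inequality of \cite{W}. The Appendix extends it to all Dirichlet forms.

\item The proof of Theorem \ref{thm-main} borrows three ideas from the work of Lee, Oveis Gharan and Trevisan on the linear Laplacian of a graph \cite{LOT}, see also \cite{LO}. These are the embedding of the space into a sphere by means of eigenfunctions, the bound on the mass of small balls, and the use of cut-offs on that sphere. The iteration in Lemma \ref{lem-scale} is of De Giorgi type, as in the volume estimate of \cite{Ca}. What we add is a substitute for orthogonality when $p\neq2$, cut-offs adapted to the nonlinear ground state representation, a choice of scale which makes the constant independent of the number of eigenvalues, and a median argument which treats all energies at once. For $V=0$ in $\R^N$ one could instead adapt the covering method of \cite{BS,R}. That method needs Poincar\'e inequalities on cubes, which a general $Q_0$ does not satisfy.

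\item If $V$ and $W$ are bounded, \eqref{minimax} does not change when all compact symmetric subsets of $W^{1,p}_0(D)\setminus\{0\}$ of genus at least $k$ are admitted. Indeed, such a set can be moved into a finite dimensional subspace of $C_c^\infty(D)$ by an odd map close to the identity. So these are the usual Ljusternik--Schnirelman values. We never use that they are attained. For $p\neq2$ there may be other eigenvalues \cite{Bo}, and we make no statement about those.

\item Section \ref{sec-general} uses no Euclidean geometry of $\Omega$, so its results hold on weighted Riemannian manifolds with the same constants. These constants are large, and we do not address their optimal values.
\end{enumerate}
\end{rems}

\subsection{Preliminaries and notation}
We write $p_-=\min\{p,2\}$, $p_+=\max\{p,2\}$, $\jap x=(1+|x|^2)^{1/2}$ and, if $p<N$, $p^*=Np/(N-p)$. The signed power of $a\in\R$ is $[a]^\theta=|a|^\theta\,{\rm sgn}\,a$. The symbol $\asymp$ denotes a two-sided bound by positive constants, and $\Lip_c$ is the space of compactly supported Lipschitz functions.

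If $0\leq w\in\Lip_c(\Omega)$, $w\not\equiv0$, vanishes outside an open set $D$, then
\begin{equation}\label{test}
\lambda_1(W;D)\leq Q_W[w]/\|w\|_p^p .
\end{equation}
To see this, mollify $(w-\varepsilon)_+$ and let $\varepsilon\to0$.

For $a,\xi\geq0$ let $\Phi(a,\xi)=\xi^2(a+\xi)^{p-2}$, with $\Phi(a,0)=0$. Put
\[
\psi=|\nabla\phi|/\phi,\qquad \cL[v]=\phi^p\,\Phi\big(\psi|v|,|\nabla v|\big).
\]
We shall use the simplified energy of \cite[Lemma 2.2]{PTT}:
\begin{equation}\label{gsr}
Q_0[\phi v]\asymp\int_\Omega\cL[v]\dx,\qquad v\in\Lip_c(\Omega),
\end{equation}
with constants depending only on $p$. Indeed, test the equation for $\phi$ with $\phi|v|^p$. This shows that $Q_0[\phi v]$ is the integral of $|A+B|^p-|A|^p-p|A|^{p-2}A\cdot B$, where $A=v\nabla\phi$ and $B=\phi\nabla v$. By Taylor's formula in the plane of $A$ and $B$, this integrand is comparable to $\Phi(|A|,|B|)=\cL[v]$.

\begin{lem}\label{lem-Phi}
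Let $a,\xi,g\geq0$.
\begin{enumerate}
\item For every $\delta>0$ we have $\xi^p\leq\delta a^p+C(p,\delta)\,\Phi(a,\xi)$.
\item If $0\leq h\leq1$, $\Lambda\geq1$ and $\xi\leq\Lambda hg$, then $\Phi(ah^2,\xi)\leq\Lambda^{p_+}\Phi(a,g)$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) If $\xi^p>\delta a^p$, then $a+\xi\asymp\xi$.

(2) Since $0\leq\xi\,\partial_\xi\log\Phi\leq p_+$, we have $\Phi(ah^2,\xi)\leq\Lambda^{p_+}\Phi(ah^2,hg)$. If $p\geq2$, then $\Phi$ increases in both variables, and the claim follows. If $p<2$, the inequality $ah^2+hg\geq h^2(a+g)$ gives $\Phi(ah^2,hg)\leq h^{2p-2}\Phi(a,g)\leq\Phi(a,g)$.
\end{proof}

\section{\bf The general case}\label{sec-general}

\subsection{\bf Lower bounds}
The first inequality in \eqref{main} is the classical argument with disjoint supports, cf.~\cite{GNY}.

\begin{prop}\label{prop-lower}
Let $D_1,\dots,D_n\subset\Omega$ be disjoint open sets, ordered so that $E_1(W;D_k)$ is nonincreasing in $k$. Then $E_k(W)\geq E_1(W;D_k)$ for $k\leq n$.
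\end{prop}

\begin{proof}
Let $0<E<E_1(W;D_k)$. For $i\leq k$ choose $u_i\in C_c^\infty(D_i)$ with $Q_W[u_i]<-E\|u_i\|_p^p$. Every nonzero linear combination of $u_1,\dots,u_k$ satisfies the same inequality. The unit sphere of their span belongs to $\Sigma_k(\Omega)$ by the Borsuk--Ulam theorem. Hence $E_k(W)\geq E$.
\end{proof}

\subsection{\bf Upper bounds}
The second inequality in \eqref{main} rests on the next proposition.

\begin{prop}\label{prop-upper}
Let $s>0$. Let $e_1\geq\dots\geq e_n>0$ satisfy $e_k<E_k(W)$, and let $a_1\geq\dots\geq a_n>0$. Then there are at most countably many pairwise disjoint open sets $D_i\subset\Omega$, numbers $t_i\geq1$ and indices $\kappa_i\in\{1,\dots,n\}$ such that
\[
E_1(t_iW;D_i)\geq e_{\kappa_i}\qquad\text{and}\qquad\sum_{k=1}^na_k\leq C(p,s)\sum_it_i^{-s}a_{\kappa_i}.
\]
\end{prop}

We first construct the objects used in its proof. For each $k\leq n$ choose $\A_k\in\Sigma_k(\Omega)$ on which
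\[
Q_0[u]+e_k\|u\|_p^p<\int_\Omega W|u|^p\dx .
\]
Suppose that $u_1,\dots,u_{k-1}$ have been chosen. The map
\[
\A_k\ni u\ \longmapsto\ \Big(\int_\Omega W\,[u]^{p/2}[u_j]^{p/2}\dx\Big)_{j<k}\in\R^{k-1}
\]
is odd and continuous, so it has a zero. Let $u_k$ be a positive multiple of this zero with $\int W|u_k|^p\dx=a_k$. We obtain $u_1,\dots,u_n\in C_c^\infty(\Omega)$ with
\begin{equation}\label{orth}
\int_\Omega W\,[u_j]^{p/2}[u_k]^{p/2}\dx=a_k\,\delta_{jk},\qquad Q_0[u_k]+e_k\|u_k\|_p^p\leq a_k .
\end{equation}

Equip $\R^n$ with the norm $\|y\|=(\sum_k|y_k|^{p_-})^{1/p_-}$. Let $\s$ be its unit sphere and $B(y,r)$ its open balls. Put $\rho=\sum_k|u_k|^p$ and define the continuous map
\[
\Theta:\{\rho>0\}\to\s,\qquad\Theta=\rho^{-1/p_-}\big([u_1]^{p/p_-},\dots,[u_n]^{p/p_-}\big).
\]
Let $\sigma$ be the image of the measure $W\rho\dx$ under $\Theta$. Its total mass is
\[
S=\sum_{k=1}^na_k .
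\]
The sets $D_i$ will be preimages of small balls. The first lemma assigns an energy to each such ball. Throughout, $r_0=1/32$.

\begin{lem}\label{lem-median}
For every $y\in\s$ there is an index $\kappa=\kappa(y)$ such that
\[
\sigma(B(y,r_0))\leq5a_\kappa\qquad\text{and}\qquad e_\kappa\,\rho\leq5\sum_ke_k|u_k|^p\quad\text{on }\ \Theta^{-1}(B(y,r_0)).
\]
\end{lem}

\begin{proof}
For $z\in\s$ the vector $\hat z=([z_k]^{p_-/2})_k$ has Euclidean length one. Since $|[a]^\theta-[b]^\theta|\leq2^{1-\theta}|a-b|^\theta$ for $0<\theta\leq1$, we have
\[
|\hat z-\hat y|^2\leq2\|z-y\|^{p_-}\leq1/16\qquad\text{for }\ z\in\s\cap B(y,r_0).
\]
Let $\kappa$ be the least index with $\sum_{k\leq\kappa}\hat y_k^2\geq1/2$. Then also $\sum_{k\geq\kappa}\hat y_k^2\geq1/2$. Hence there are Euclidean unit vectors $b'$ and $b''$, supported in $\{k\leq\kappa\}$ and $\{k\geq\kappa\}$ respectively, whose scalar products with $\hat y$ are at least $2^{-1/2}$. Their scalar products with $\hat z$ are at least $2^{-1/2}-1/4>5^{-1/2}$. As $\rho^{1/2}\hat\Theta=([u_k]^{p/2})_k$, it follows that
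\[
\rho\leq5\Big(\sum_kb_k[u_k]^{p/2}\Big)^2\qquad\text{on }\ \Theta^{-1}(B(y,r_0)),\quad b\in\{b',b''\}.
\]
Take $b=b''$, multiply by $W$ and integrate. By \eqref{orth},
\[
\sigma(B(y,r_0))\leq5\sum_k(b_k'')^2a_k\leq5a_\kappa .
\]
For $b=b'$ the Cauchy--Schwarz inequality gives $\rho\leq5\sum_{k\leq\kappa}|u_k|^p$. This proves the second claim, because $e_k\geq e_\kappa$ for $k\leq\kappa$.
\end{proof}

For a ball $B=B(y,R)$ with $R\leq1$ let
\[
h_B(z)=\min\big\{1,\ 2(1-\|z-y\|/R)_+\big\},\qquad w_B=\rho^{1/p}\,h_B(\Theta)^2,
\]
with $w_B=0$ where $\rho=0$. The function $w_B$ vanishes outside the open set $\Theta^{-1}(B)$, and $w_B^p=\rho$ on $\Theta^{-1}(B(y,R/2))$.

\begin{lem}\label{lem-cut}
We have $w_B\in\Lip_c(\Omega)$. If the balls $B_i$ are disjoint and have radii $R_i\leq1$, then
\begin{equation}\label{cut}
\sum_iR_i^{p_+}Q_0[w_{B_i}]\leq C(p)\sum_kQ_0[u_k].
\end{equation}
\end{lem}

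\begin{proof}
Put $v_k=u_k/\phi\in C^1_c(\Omega)$, $\varrho=(\sum_k|v_k|^p)^{1/p}$ and $\Psi=([v_k]^{p/p_-})_k$. Then $\Psi$ is of class $C^1$, $\|\Psi\|=\varrho^{p/p_-}$ and $\Theta=\Psi/\|\Psi\|$. On $\{\varrho>0\}$ define
\[
g=\varrho^{1-p/p_-}\Big(\sum_k|v_k|^{p-p_-}|\nabla v_k|^{p_-}\Big)^{1/p_-}.
\]
H\"older's inequality gives $g^p\leq\sum_k|\nabla v_k|^p$, with equality if $p\leq2$. For the derivative $\partial$ in any unit direction we have $\|\partial\Psi\|\leq\frac p{p_-}\|\Psi\|\,g/\varrho$. Therefore
\[
|\nabla\varrho|\leq g,\qquad\|\partial\Theta\|\leq2p\,g/\varrho .
\]
Let $h=h_B(\Theta)$ and $\zeta=w_B/\phi=\varrho h^2$. Then $|\nabla h|\leq4pg/(R\varrho)$, and so
\begin{equation}\label{gradient}
|\nabla\zeta|\leq9pR^{-1}hg\qquad\text{a.e. on }\{\varrho>0\}.
\end{equation}
Since $g$ is bounded and $0\leq\zeta\leq\varrho$, we conclude that $\zeta$ and $w_B$ belong to $\Lip_c(\Omega)$. By Lemma \ref{lem-Phi}(2),
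\begin{equation}\label{cut1}
\cL[\zeta]\leq(9p/R)^{p_+}\,\phi^p\,\Phi(\psi\varrho,g)\,\one_{\Theta^{-1}(B)}\qquad\text{a.e.}
\end{equation}

We claim that
\begin{equation}\label{cut2}
\Phi(\psi\varrho,g)\leq C(p)\,T,\qquad\text{where }\ T=\sum_k\Phi(\psi|v_k|,|\nabla v_k|).
\end{equation}
If $p\geq2$, then $\Phi(a,\xi)\asymp\xi^p+a^{p-2}\xi^2$. So \eqref{cut2} follows from $g^p\leq\sum_k|\nabla v_k|^p$ and $\varrho^{p-2}g^2=\sum_k|v_k|^{p-2}|\nabla v_k|^2$. If $p<2$, the H\"older and Minkowski inequalities give
\[
g^p=\sum_k|\nabla v_k|^p\leq T^{p/2}\Big(\sum_k(\psi|v_k|+|\nabla v_k|)^p\Big)^{1-p/2}\leq T^{p/2}(\psi\varrho+g)^{p(1-p/2)} .
\]
Raising this to the power $2/p$ gives \eqref{cut2} with constant one.

By \eqref{cut1} and \eqref{cut2}, $R^{p_+}\cL[\zeta]\leq C(p)\one_{\Theta^{-1}(B)}\sum_k\cL[v_k]$. The sets $\Theta^{-1}(B_i)$ are disjoint, so \eqref{cut} follows from \eqref{gsr}.
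\end{proof}

The last lemma selects the radii. Its constant does not depend on the dimension $n$.

\begin{lem}\label{lem-scale}
For every $s>0$ there is $K=K(p,s)$ such that for $\sigma$-almost every $y$ there exists $r\in(0,r_0]$ with $\sigma(B(y,r/10))>0$ and
\begin{equation}\label{scale}
\sigma(B(y,r))\left(r^{-p_+}\frac{\sigma(B(y,r))}{\sigma(B(y,r/10))}\right)^{s}\leq K\,\sigma(B(y,r_0)).
\end{equation}
\end{lem}

\begin{proof}
The derivative of Lebesgue measure with respect to $\sigma$ is finite $\sigma$-almost everywhere \cite[Theorem 2.12]{Mt}, and all norms on $\R^n$ are equivalent. Hence $\sigma$-almost every $y$ satisfies
\begin{equation}\label{density}
\liminf_{r\to0}\,r^{-n}\sigma(B(y,r))>0 .
\end{equation}
Fix such a point, and put
\[
x_j=\frac{\sigma(B(y,10^{-j}r_0))}{\sigma(B(y,r_0))},\qquad\beta=(p_++1)s,\qquad K=\big(r_0^{-p_+}10^{\beta}\big)^s .
\]
Suppose that \eqref{scale} fails for all $r=10^{-j}r_0$, $j\geq0$. Then $x_0=1$ and
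\[
x_{j+1}\leq10^{-\beta+jp_+}\,x_j^{1+1/s}.
\]
If $x_j\leq10^{-j\beta}$, this gives $x_{j+1}\leq10^{-\beta-j}x_j\leq10^{-(j+1)\beta}$. By induction both inequalities hold for all $j$. Thus $x_j\leq10^{-j(j-1)/2}$, which contradicts \eqref{density}.
\end{proof}

\begin{proof}[\bf Proof of Proposition \ref{prop-upper}]
For $\sigma$-almost every $y\in\s$ choose $r=r(y)$ by Lemma \ref{lem-scale}, and consider the balls $B(y,r(y)/5)$. By the Vitali covering lemma \cite[Theorem 1.2]{He}, there is an at most countable disjoint subfamily $B_i=B(y_i,R_i)$, $R_i=r(y_i)/5$, such that the balls $B(y_i,5R_i)$ cover $\sigma$-almost all of $\s$. Put
\[
\sigma_i^+=\sigma(B(y_i,5R_i)),\qquad\sigma_i^-=\sigma(B(y_i,R_i/2))>0,
\]
and let $D_i=\Theta^{-1}(B_i)$, $w_i=w_{B_i}$ and $\kappa_i=\kappa(y_i)$. Then
\begin{equation}\label{cover}
\sum_i\sigma_i^+\geq S,\qquad\int_\Omega Ww_i^p\dx\geq\sigma_i^- .
\end{equation}

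Let $\nu_i=R_i^{p_+}\big(Q_0[w_i]+e_{\kappa_i}\|w_i\|_p^p\big)$. By Lemma \ref{lem-median}, $e_{\kappa_i}w_i^p\leq5\,\one_{D_i}\sum_ke_k|u_k|^p$. Together with Lemma \ref{lem-cut} and \eqref{orth}, this gives
\[
\sum_i\nu_i\leq C_0\sum_k\big(Q_0[u_k]+e_k\|u_k\|_p^p\big)\leq C_0S,\qquad C_0=C_0(p)\geq1 .
\]
The indices with $\nu_i>2C_0\sigma_i^+$ therefore contribute at most $S/2$ to $\sum_i\sigma_i^+$. We discard them. The remaining indices satisfy
\begin{equation}\label{half}
\sum_i\sigma_i^+\geq S/2 .
\end{equation}

For each remaining $i$ define $t_i=2C_0R_i^{-p_+}\sigma_i^+/\sigma_i^-\geq1$. By \eqref{cover},
\[
Q_0[w_i]+e_{\kappa_i}\|w_i\|_p^p\leq2C_0R_i^{-p_+}\sigma_i^+\leq t_i\int_\Omega Ww_i^p\dx .
\]
Hence $E_1(t_iW;D_i)\geq e_{\kappa_i}$ by \eqref{test}. Finally, \eqref{scale} and Lemma \ref{lem-median} give
\[
\sigma_i^+\,t_i^s\leq(2C_05^{p_+})^sK\,\sigma(B(y_i,r_0))\leq C(p,s)\,a_{\kappa_i}.
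\]
Inserting this in \eqref{half} completes the proof.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thm-main}]
The first inequality follows from Proposition \ref{prop-lower}. For the second, let $0<\varepsilon<1$, $e_k=\min\{(1-\varepsilon)E_k(W),1/\varepsilon\}$ and $a_k=f(e_k)$. Let $n$ be any index with $a_n>0$, and apply Proposition \ref{prop-upper} with $s+1$ in place of $s$. We group the sets $D_i$ according to the integer $l\geq0$ for which $2^{l-1}<t_i\leq2^l$. For such $i$ we have $a_{\kappa_i}\leq f(E_1(2^lW;D_i))$. Therefore
\[
\sum_{k=1}^nf(e_k)\leq C\sum_{l\geq0}2^{-l(s+1)}\,\cP_f(2^lW)\leq2C\sup_{t\geq1}t^{-s}\,\cP_f(tW).
\]
So the same bound holds for $\sum_kf(e_k)$. Let $\varepsilon\to0$ and use the left continuity of $f$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thm-transfer}]
For $t\geq1$ and an open set $D\subset\Omega$, assumption \eqref{one} gives
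\[
f(E_1(tW;D))\leq f(E_1(tW\one_D))\leq t^s\int_DG(x,W(x))\dx .
\]
Hence $t^{-s}\cP_f(tW)\leq\int_\Omega G(x,W(x))\dx$, and Theorem \ref{thm-main} applies.
\end{proof}

\begin{proof}[\bf Proof of Corollary \ref{cor-sob}]
Assume \eqref{sob} and let $0<E<E_1(W)$. There is $u\neq0$ with
\[
Q_0[u]+E\|u\|_p^p\leq\int_\Omega W|u|^p\dx\leq\|W\|_s\|u\|_q^p ,
\]
so $E^\gamma\leq K^s\|W\|_s^s$. This is \eqref{one} with $G(x,\tau)=K^s\tau^s$, and \eqref{lt} follows.

Conversely, assume \eqref{lt} and let $E>0$. If $L\|W\|_s^s<E^\gamma$, then $E_1(W)<E$, and so $\int W|u|^p\dx\leq Q_0[u]+E\|u\|_p^p$. The supremum over such $W$ gives \eqref{sob}.
\end{proof}

\begin{rem}
Let $N<p$ and $E>0$, and put $\mathcal G_E(x)=\sup_u|u(x)|^p/(Q_0[u]+E\|u\|_p^p)$. If $E_1(W)>E$, then $\int\mathcal G_EW\dx\geq1$. Theorem \ref{thm-transfer} with $f=\one_{(E,\infty]}$ gives
\[
\#\{k:\lambda_k(W)<-E\}\leq C(p)\int_\Omega\mathcal G_E(x)W(x)\dx .
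\]
For $p=2$, $\mathcal G_E$ is the diagonal of the resolvent kernel. So this is the Birman--Schwinger trace bound, now for all $p>N$.
\end{rem}

\section{\bf The case $V=0$}\label{sec-zero}

For the applications we only have to estimate the ground state energy. Here $\Omega=\R^N$ and $\phi=1$.

\begin{proof}[\bf Proof of Theorem \ref{thm-LT}(1)]
Put $s=\gamma+N/p\geq1$, $q=ps/(s-1)$ and $\theta=N/(ps)$. For the stated values of $\gamma$ we have the Gagliardo--Nirenberg inequality
\[
\|u\|_q\leq C\|\nabla u\|_p^\theta\|u\|_p^{1-\theta}.
\]
Since $1-\theta=\gamma/s$, Young's inequality turns this into \eqref{sob}. Now apply Corollary \ref{cor-sob}.
\end{proof}

The choice $\gamma=1-N/p$ gives the first row of Table \ref{table}. The second row comes from the following bound.

\begin{prop}\label{prop-log}
If $p=N$, then
\[
\log^{1-N}\big(e+1/E_1(W)\big)\leq C(N)\int_{\R^N}W\log^{N-1}(e+W)\dx .
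\]
\end{prop}

\begin{proof}
Let $0<E<E_1(W)$. Choose $0\leq u\in\Lip_c(\R^N)$ with
\[
1=\|\nabla u\|_N^N+E\|u\|_N^N\leq\int Wu^N\dx .
\]
The set $D=\{u>1\}$ has measure at most $1/E$. By the Moser--Trudinger inequality \cite{Mo}, there is $\beta=\beta(N)>0$ such that $\xi=\beta(u-1)_+^{N/(N-1)}$ satisfies
\[
\int_De^\xi\dx\leq C|D|\leq C/E .
\]
Let $A\geq1$. At each point either $\xi\leq2\log(e+AW)$ or $W\leq A^{-1}e^{\xi/2}$. Since $u^N\leq C(1+\xi^{N-1})$, it follows that
\[
Wu^N\leq CW\log^{N-1}(e+AW)+CA^{-1}e^\xi\one_D .
\]
Integration gives
\[
1\leq C\int W\log^{N-1}(e+AW)\dx+\frac{C_1}{AE}\,.
\]
Take $A=\max\{1,2C_1/E\}$. Then $\log(e+AW)\leq C\log(e+1/E)\log(e+W)$, and the claim follows as $E\to E_1(W)$.
\end{proof}

The function $G(\tau)=\tau\log^{N-1}(e+\tau)$ satisfies $G(t\tau)\leq t^NG(\tau)$ for $t\geq1$. So Theorem \ref{thm-transfer} applies, and Theorem \ref{thm-critical} is proved for $N\leq p$.

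\section{\bf The case $V\neq0$}\label{sec-V}

In this section $p<N$.

\subsection{\bf Hardy potentials}
For the point singularity we need a Hardy--Sobolev interpolation inequality. Inequalities of this type are well known, and we include a proof which covers all $p$.

\begin{prop}\label{prop-hardy}
Let $\Omega$ and $V$ be as in Theorem \ref{thm-LT}(2), and let $p<q<p^*$. Then
\[
\|u\|_q^p\leq C(N,p,q)\big(Q_0[u]+\|u\|_p^p\big),\qquad u\in C_c^\infty(\Omega).
\]
\end{prop}

\begin{proof}
Take $\phi=|x|^{(p-N)/p}$, so that $\psi=(N-p)/(p|x|)$, and write $u=\phi v$. For $\varepsilon>0$ put $m=\min\{|x|,1\}^\varepsilon$ and
\[
I=\int m\,|x|^{-p}|u|^p\dx,\qquad J=\int m\,\phi^p|\nabla v|^p\dx .
\]
Let $\chi\in C_c^\infty(\{|x|<2\})$ equal one for $|x|\leq1$. Apply the Hardy inequality
\[
\int_0^\infty r^{\varepsilon-1}|y|^p\dr\leq(p/\varepsilon)^p\int_0^\infty r^{\varepsilon+p-1}|y'|^p\dr
\]
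to $\chi v$ along rays. This gives $I\leq C(J+\|u\|_p^p)$. By Lemma \ref{lem-Phi}(1) and \eqref{gsr}, $J\leq C\delta I+C_\delta Q_0[u]$ for every $\delta>0$. Taking $\delta$ small, we get
\[
\|\nabla(m^{1/p}u)\|_p^p\leq C(I+J)\leq C\big(Q_0[u]+\|u\|_p^p\big).
\]
By the Sobolev inequality, the right hand side controls $\|m^{1/p}u\|_{p^*}^p$. On $\{|x|>1\}$ the claim now follows by interpolation between $L^p$ and $L^{p^*}$. On $\{|x|<1\}$ it follows from H\"older's inequality, if $\varepsilon$ is so small that $|x|^{-\varepsilon/p}\in L^r_\loc(\R^N)$ for $1/r=1/q-1/p^*$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thm-LT}(2) and (3)]
Put $s=\gamma+N/p$ and $q=ps/(s-1)$. In case (2) we have $p<q<p^*$. Proposition \ref{prop-hardy}, applied to $u(E^{-1/p}\,\cdot)$, gives \eqref{sob}.

In case (3) we use the theorem of Frank and Loss \cite{FL}: if $2\leq p<N$ and $\Omega$ is convex, then this functional satisfies $\|u\|_{p^*}^p\leq C(N,p)\,Q_0[u]$ on $C_c^\infty(\Omega)$. This is \eqref{sob} for $\gamma=0$. For $\gamma>0$, interpolate between $L^p$ and $L^{p^*}$ and use Young's inequality. In both cases Corollary \ref{cor-sob} finishes the proof.
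\end{proof}

\subsection{\bf Compactly supported critical potentials}
Let $V\in C_c(\R^N)$ be critical and take $\phi=\phi_0$. Constants may now depend on $N$, $p$ and $V$. We write $U_r=\{|x|<r\}$. We have
\begin{equation}\label{phi0}
\phi_0\asymp\jap x^{-\frac{N-p}{p-1}},\qquad\psi\leq C\jap x^{-1}.
\end{equation}
For the first estimate see \cite[Section 1.3]{DKP}. The second follows from the first and the interior gradient estimate for $p$-harmonic functions. Thus
\[
\phi_0^p\asymp\jap x^{d-N},\qquad\text{where }\ d=\frac{p^2-N}{p-1}<p .
\]
Distinguishing the cases $d>0$, $d=0$ and $d<0$, we see that the gauge of Table \ref{table} satisfies
\begin{equation}\label{gauge}
f(E)\asymp E\int_{U_R}\phi_0^p\dx,\qquad R=E^{-1/p},\quad0<E\leq1 .
\end{equation}

\begin{lem}\label{lem-H}
Let $z$ be a Lipschitz function on $\R^N$ which is constant outside a compact set and vanishes on a subset of $U_1$ of measure at least $|U_1|/2$. Then
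\[
\int\phi_0^p\big(|\nabla z|^p+\jap x^{-p}|z|^p\big)\dx\leq C\int\cL[z]\dx .
\]
\end{lem}

\begin{proof}
The Poincar\'e inequality gives $\int_{U_2}|z|^p\dx\leq C\int_{U_2}|\nabla z|^p\dx$. Since $d<p$, functions with $y(1)=0$ satisfy the Hardy inequality
\[
\int_1^\infty r^{d-1-p}|y|^p\dr\leq\Big(\frac p{p-d}\Big)^p\int_1^\infty r^{d-1}|y'|^p\dr .
\]
Apply it along rays to $(1-\chi)z$, with $\chi$ as in the proof of Proposition \ref{prop-hardy}. The two estimates yield
\[
\int\phi_0^p\jap x^{-p}|z|^p\dx\leq C\int\phi_0^p|\nabla z|^p\dx<\infty .
\]
On the other hand, Lemma \ref{lem-Phi}(1) and \eqref{phi0} give
\[
\int\phi_0^p|\nabla z|^p\dx\leq C\delta\int\phi_0^p\jap x^{-p}|z|^p\dx+C_\delta\int\cL[z]\dx .
\]
Take $\delta$ small.
\end{proof}

\begin{prop}\label{prop-split}
Let $0\leq u\in\Lip_c(\R^N)$, and let $\tau\geq0$ be a median of $u/\phi_0$ on $U_1$. Then there is a function $w\geq0$ such that
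\begin{equation}\label{split1}
u\leq2\tau\phi_0+4w,\qquad\|w\|_{p^*}^p\leq CQ_0[u].
\end{equation}
Moreover,
\begin{equation}\label{split2}
f(E)\,\tau^p\leq C\big(Q_0[u]+E\|u\|_p^p\big),\qquad0<E\leq1 .
\end{equation}
\end{prop}

\begin{proof}
Let $v=u/\phi_0$. Put $z=vh^2$, where $h=(1-\tau/v)_+$ on $\{v>0\}$ and $h=0$ elsewhere. Then $z\in\Lip_c(\R^N)$ vanishes on $\{v\leq\tau\}$, and $|\nabla z|\leq2h|\nabla v|$. By Lemma \ref{lem-Phi}(2), $\cL[z]\leq C\cL[v]$. Let $w=\phi_0z$. The Sobolev inequality, \eqref{phi0}, Lemma \ref{lem-H} and \eqref{gsr} give
\[
\|w\|_{p^*}^p\leq C\|\nabla w\|_p^p\leq CQ_0[u].
\]
Since $v\leq4z$ wherever $v>2\tau$, this proves \eqref{split1}.

For \eqref{split2} we may assume that $\tau>0$. This time put $z=\tau h^2$ with $h=\min\{1,2(1-v/\tau)_+\}$. Then $z=0$ on $\{v\geq\tau\}$ and $z=\tau$ on $\{v\leq\tau/2\}$. On the remaining set we have $v\asymp\tau$ and $|\nabla z|\leq4h|\nabla v|$. So again $\cL[z]\leq C\cL[v]$, and Lemma \ref{lem-H} gives
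\[
\tau^p\int_{\{v\leq\tau/2\}}\phi_0^p\jap x^{-p}\dx\leq CQ_0[u].
\]
On $U_R$ with $R=E^{-1/p}$ we have $E\leq C\jap x^{-p}$. Splitting $U_R$ according to whether $v\leq\tau/2$ or not, we obtain
\[
E\tau^p\int_{U_R}\phi_0^p\dx\leq CQ_0[u]+2^pE\|u\|_p^p .
\]
By \eqref{gauge} this is \eqref{split2}.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thm-critical} for $N>p$]
Let $0<E<\min\{E_1(W),1\}$. Choose $0\leq u\in\Lip_c(\R^N)$ with $1=Q_0[u]+E\|u\|_p^p\leq\int Wu^p\dx$. By Proposition \ref{prop-split} and H\"older's inequality,
\[
1\leq\frac{C}{f(E)}\int W\phi_0^p\dx+C\|W\|_{N/p}\,.
\]
One of the two terms is at least $1/2$, and $f\leq1$. In either case
\[
f(E)\leq C\int\big(W\phi_0^p+W^{N/p}\big)\dx .
\]
Letting $E\to\min\{E_1(W),1\}$, we obtain the same bound for $f(E_1(W))$. Theorem \ref{thm-transfer} with $s=N/p$ now gives \eqref{form}.

To prove \eqref{count}, let $\tilde Q_0[u]=Q_0[u]+\int_{U_1}|u|^p\dx$, and let $\tilde\lambda_k$ be the corresponding minimax eigenvalues. Apply \eqref{split1} to $|u|$. Since $\phi_0\in L^{p^*}(\R^N)$ and $\tau^p\leq C\int_{U_1}|u|^p\dx$, we get $\|u\|_{p^*}^p\leq C\tilde Q_0[u]$. Hence, by Corollary \ref{cor-sob},
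\begin{equation}\label{tilde}
\#\{k:\tilde\lambda_k(W)<0\}\leq C\int W^{N/p}\dx .
\end{equation}
Let $\ell(u)=\int_{U_1}v\dx$, where $v=u/\phi_0$. If $\ell(u)=0$, the Poincar\'e inequality and Lemma \ref{lem-Phi}(1) give
\[
\int_{U_1}|v|^p\dx\leq C\delta\int_{U_1}|v|^p\dx+C_\delta Q_0[u].
\]
Thus $\tilde Q_0\leq C_1Q_0$ on $\ker\ell$, cf.~\cite{PT}.

Now let $k\geq2$ and $\lambda_k(W)<0$, and take $\A\in\Sigma_k(\R^N)$ on which $Q_W<0$. Then $\A\cap\ker\ell\in\Sigma_{k-1}(\R^N)$. Indeed, an odd continuous map from this set to $\R^{k-2}$ has an odd continuous extension $F$ to $\A$, and $(F,\ell)$ has a zero. It follows that $\tilde\lambda_{k-1}(C_1W)<0$. Together with \eqref{tilde}, this proves \eqref{count}.
\end{proof}

\appendix
\section{\bf The case of Dirichlet forms}

For $p=2$ the argument does not need the operator to be local. Let $(X,\mu)$ be a $\sigma$-finite measure space and let $\cE$ be a symmetric Dirichlet form on $L^2(X,\mu)$. For bounded measurable $W\geq0$, let $E_k(W)$ be the negative parts of the Courant--Fischer values of $\cE[u]-\int Wu^2\,\mathrm d\mu$.

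\begin{thm}
Let $f$, $G$ and $s$ be as in Theorem \ref{thm-transfer}, with $X$ in place of $\Omega$ and $G$ jointly measurable. If $f(E_1(W))\leq\int_XG(x,W(x))\,\mathrm d\mu$ for all bounded $W\geq0$, then
\[
\sum_kf(E_k(W))\leq C(s)\int_XG(x,W(x))\,\mathrm d\mu
\]
for all bounded $W\geq0$.
\end{thm}

\begin{proof}
We repeat the proof of Proposition \ref{prop-upper} with $Q_0=\cE$ and with $u_k$ in the domain of $\cE$. The sets $D_i$ are now only measurable, and the functions $w_i$ show that $E_1(t_iW\one_{D_i})\geq e_{\kappa_i}$. With $a_k=f(e_k)$ we obtain
\[
\sum_{k=1}^nf(e_k)\leq C(s)\sum_it_i^{-s}f(E_1(t_iW\one_{D_i}))\leq C(s)\int_XG(x,W(x))\,\mathrm d\mu ,
\]
and we conclude as before. Only Lemma \ref{lem-cut} needs a new proof.

We have $R_iw_{B_i}=F_i(u_1,\dots,u_n)$, where $F_i(\xi)=R_i|\xi|\,h_{B_i}(\xi/|\xi|)^2$ and $F_i(0)=0$. By the computation leading to \eqref{gradient}, $F_i$ has Lipschitz constant at most $18$ on $\R^n$. At most one $F_i$ is nonzero at any point, so
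\begin{equation}\label{lip}
\sum_i|F_i(\xi)-F_i(\xi')|^2\leq2\cdot18^2\,|\xi-\xi'|^2,\qquad\xi,\xi'\in\R^n .
\end{equation}
Let $P_t$ be the semigroup of $\cE$ and $\cE_t[u]=t^{-1}(u-P_tu,u)$. For a simple function $u=\sum_jc_j\one_{X_j}$ with disjoint sets $X_j$ of finite measure, the Markov property gives
\[
\cE_t[u]=\sum_{j<l}J_{jl}(c_j-c_l)^2+\sum_jK_jc_j^2 ,
\]
where $J_{jl},K_j\geq0$ do not depend on the numbers $c_j$. Hence \eqref{lip} implies
\[
\sum_i\cE_t[F_i(u_1,\dots,u_n)]\leq2\cdot18^2\sum_k\cE_t[u_k]
\]
for simple functions $u_k$, and by approximation for all $u_k\in L^2$. As $t\searrow0$, $\cE_t[u]$ increases to $\cE[u]$ on the domain of $\cE$ and to infinity outside it \cite[Lemma 1.3.4]{FOT}. So the $w_{B_i}$ belong to that domain and \eqref{cut} holds.
\end{proof}

The theorem applies equally to forms which become Markovian after a ground state transform, since that transform does not change the numbers $E_k(W)$.

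\end{document}
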